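\documentclass{article}
\usepackage[margin=1.5in]{geometry}
\usepackage{indentfirst}
\usepackage{cite,amsmath,amssymb,amsfonts,amsthm,enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}

\begin{document}

\title{Deterministic Construction of Reed--Solomon and Gabidulin Codes with Support Constrained\\ Generator Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The GM-MDS theorem determines which zero patterns can be imposed on the generator matrix of a Reed--Solomon code, and Yildiz and Hassibi proved that the same patterns can be imposed on Gabidulin codes. Both are existence results, and finding the evaluation points efficiently was left open.
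In this paper, we give a deterministic polynomial time algorithm that constructs an $[n,k]$ Reed--Solomon code for every admissible pattern, over every finite field with at least $n+k-1$ elements. This is the field size of the existence theorem.
For Gabidulin codes over $\F_{q^s}$, we give a deterministic polynomial time algorithm for every $s\geq n$ whenever $q$ exceeds the number $m$ of distinct zero sets, and in particular whenever $q>k$. For smaller $q$, we construct Gabidulin codes in time $(qs)^{O(m)}$, and maximum rank distance codes in polynomial time at the cost of a logarithmic factor in $s$.
For patterns that are not admissible, the same algorithms produce subcodes with the largest possible distance.
\end{abstract}

\section{Introduction}
When a codeword is assembled by several sources, each of which knows only part of the message, certain entries of the generator matrix must be zero. This happens in multiple access networks \cite{halbawi2014rs,dau2015simple} and in weakly secure data exchange \cite{yan2014}. One would like to meet such constraints with a Reed--Solomon code, which has the best Hamming distance, a small alphabet and a fast decoder. Dau \textit{et al.} \cite{dau2014} conjectured that a Hall-type condition on the zeros is all that is needed, over any field with at least $n+k-1$ elements, where $n$ is the length and $k$ the dimension. This statement, now the GM-MDS theorem, was proved by Lovett \cite{lovett} and by Yildiz and Hassibi \cite{yh1}.

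In random linear network coding, errors are measured by rank, and Gabidulin codes take the place of Reed--Solomon codes. Halbawi \textit{et al.} \cite{halbawi2014gab} designed constrained codes for networks with up to three sources. Yildiz and Hassibi \cite{yh2} then showed that the same Hall-type condition suffices for any number of sources, over $\F_{q^s}$ with $s\geq\max\{n,k-1+\log_qk\}$. Similar theorems are now known for polynomial codes \cite{bdg2}, for linearized Reed--Solomon codes \cite{liu}, in characteristic zero \cite{yrh}, and for constraints given by subspaces \cite{gxyz} (see also \cite{yz}). They also underlie the list decodability of generic Reed--Solomon codes \cite{bgm2}.

These theorems show that a certain determinant is a nonzero polynomial in the evaluation points. They do not say where it is nonzero, and \cite{yh2} ends by asking for an efficient construction. Random points work over somewhat larger fields, and direct constructions are known for special patterns \cite{halbawi2014rs,halbawi2016,greaves}. One can also look for a single code that serves many patterns at once. Explicit codes of this kind have been built over doubly exponential fields \cite{bdg1}, and Chatterjee \textit{et al.} \cite{chatterjee} recently found them in quasi-polynomial time for patterns with three distinct zero sets. To our knowledge, no deterministic polynomial time construction was known for a general pattern.

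In this paper, we give such a construction for Reed--Solomon codes, with no loss in the field size (Theorem \ref{thm:rs}). For Gabidulin codes, we give one with the optimal extension degree $s=n$, provided that $q$ exceeds the number of sources (Theorem \ref{thm:gab}). We fall short of a complete answer in one regime. If $q$ is at most the number of sources and this number is unbounded, our algorithm for Gabidulin codes (Theorem \ref{thm:smallq}) is not polynomial, and in polynomial time we only obtain maximum rank distance (MRD) codes over a larger extension (Corollary \ref{cor:mrd}).

Fixing the points one at a time does not work directly, because no criterion is known for the determinant to remain nonzero after arbitrary values are substituted. Instead, we run the induction of \cite{yh1,yh2} as a recursion in which every call returns a point where its own matrix has full rank. The case analysis is theirs. What we add is that the recursion tree has polynomial size, that its branchings can be located by minimum cuts, and that the unrelated points returned by two branches can be reconciled. For the last step we use the familiar coordinate-by-coordinate search for a common non-root, as in simultaneous matrix completion \cite{hkm}.

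Section \ref{sec:coding} states the problem and derives the constructions, assuming one algorithmic statement (Claim \ref{claim}). Section \ref{sec:algebraic} proves a more general statement, which also makes the theorem for polynomial codes constructive. Section \ref{sec:conclusion} lists what remains open.

\section{Constructing Codes with Support Constraints}
\label{sec:coding}
We begin by fixing the form of the constraints and translating them into the independence of certain spaces of polynomials. After an example and a lemma, we treat Reed--Solomon codes, Gabidulin codes and their subcodes, in this order. All algorithms are deterministic. Finite fields are given explicitly, an extension comes with a basis over its base field, and a field operation counts as one step.

\subsection{Support constraints}
Let $k\leq n$. The constrained rows of the $k\times n$ generator matrix $\mathbf G$ form $m$ groups, one for each source. Group $i$ has $d_i\geq1$ rows and a zero set $\cZ_i\subset[n]$, and we require
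\begin{equation}
\label{eq:zeros}
\mathbf G_{rj}=0\quad\text{whenever row $r$ is in group $i$ and $j\in\cZ_i$.}
\end{equation}
The other $k-\sum_id_i$ rows are free. An arbitrary pattern has this form with $m\leq k$. In an MDS code, the codewords that vanish at $z\leq k$ given positions form a space of dimension $k-z$. Hence an MDS code, and in particular an MRD code, can satisfy (\ref{eq:zeros}) only if
\begin{equation}
\label{eq:hall}
\Big|\bigcap_{i\in\Omega}\cZ_i\Big|+\sum_{i\in\Omega}d_i\leq k
\qquad\text{for all nonempty }\Omega\subset[m].
\end{equation}
This is the condition of \cite{dau2014,yh2}, with equal zero sets grouped together.

Suppose that (\ref{eq:hall}) holds. We enlarge each $\cZ_i$ to a set $\cZ_i'$ of size exactly $k-d_i$ by adding new indices that belong to no other set. The indices then form a set $[n']$ with $n'\leq n+mk$. Intersections of two or more sets do not change, so (\ref{eq:hall}) still holds. The new indices are auxiliary and will not be positions of the code.

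\subsection{Evaluation codes}
Let $\K$ be a field and let $\cP\subset\K[x]$ be a space of dimension $k$. Evaluating $\cP$ at $\alpha_1,\dots,\alpha_n\in\K$ gives a code. It is a Reed--Solomon code if $\cP=\operatorname{span}\{x^t:0\leq t<k\}$ and the points are distinct. It is a Gabidulin code if $\K=\F_{q^s}$, $\cP=\operatorname{span}\{x^{q^t}:0\leq t<k\}$ and the points are linearly independent over $\F_q$. In the latter case the code is MRD: the entries of any nonzero codeword span a space of dimension at least $n-k+1$ over $\F_q$.

For $\alpha\in\K^{n'}$, define
\begin{equation}
\cB_i(\alpha)=\{f\in\cP: f(\alpha_j)=0\text{ for all }j\in\cZ_i'\}.
\end{equation}
Its dimension is at least $d_i$. If the sum $\cB_1(\alpha)+\dots+\cB_m(\alpha)$ is direct, we can take $d_i$ independent polynomials from each $\cB_i(\alpha)$ and extend them to a basis of $\cP$. Evaluating this basis at $\alpha_1,\dots,\alpha_n$ gives a matrix that satisfies (\ref{eq:zeros}).

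The sum is direct exactly when the linear system
\begin{equation}
\label{eq:system}
f_i(\alpha_j)=0\quad(i\in[m],\ j\in\cZ_i'),\qquad f_1+\dots+f_m=0
\end{equation}
in the unknowns $f_i\in\cP$ has only the zero solution. We write $\mathbf M(\alpha)$ for its coefficient matrix, so the goal is to give $\mathbf M(\alpha)$ full column rank.

\subsection{Example}
Take $k=3$, $n=6$ and the zero sets $\{1,6\},\{2,5\},\{3,4\}$. We need the polynomials
\[
(x-\alpha_1)(x-\alpha_6),\qquad(x-\alpha_2)(x-\alpha_5),\qquad(x-\alpha_3)(x-\alpha_4)
\]
to be independent. The choice $\alpha_j=j$ fails because the three pairs have equal sums, and the choice $\alpha_j=\gamma^j$ fails because they have equal products.

Set $\alpha_1=0$ and then $\alpha_2=0$. The first two polynomials now share the factor $x$, and the problem splits in two. They must span $\{x,x^2\}$, which needs $\alpha_5\neq\alpha_6$. The third polynomial must lie outside this span, which needs $\alpha_3\alpha_4\neq0$. Over $\F_{11}$, both hold for $(\alpha_3,\dots,\alpha_6)=(3,4,5,6)$.

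We now undo the two substitutions in reverse order. With $\alpha_1=0$, the determinant of the coefficients is $7\alpha_2-12$, so $\alpha_2=2$ is allowed. It then becomes $2(1-\alpha_1)$, so $\alpha_1=7$ is allowed. The result is
\[
\mathbf G=\begin{pmatrix}0&9&1&6&2&0\\10&0&9&9&0&4\\1&2&0&0&2&6\end{pmatrix}.
\]
Here the two halves of the split involved different variables. In general they share variables, and the next lemma deals with this.

\subsection{Merging solutions}
Consider a matrix with entries in $\K[y_1,\dots,y_N]$. A \emph{section} of it in $y_j$ is a polynomial in $y_j$ obtained from a maximal minor by assigning values in $\K$ to all the other variables.

\begin{lemma}
\label{lem:merge}
Let $\mathbf M_1,\dots,\mathbf M_r$ be such matrices and let $\cS\subset\K$ be finite. Assume that for each $j$, no product of nonzero sections in $y_j$, one from each matrix, vanishes on all of $\cS$. Given points $a_1,\dots,a_r\in\K^N$ such that $\mathbf M_i(a_i)$ has full column rank, one can find $a\in\cS^N$ such that every $\mathbf M_i(a)$ has full column rank, using $rN|\cS|$ rank computations.\hfill$\diamond$
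\end{lemma}
\begin{proof}
Go through $j=1,\dots,N$. Fixing all coordinates of $a_i$ except the $j$th gives a nonzero section of $\mathbf M_i$. By assumption, some $c\in\cS$ is a root of none of these $r$ sections. So we can find, by trial, a value $c$ that may replace the $j$th coordinate of every $a_i$ without any loss of rank. After the last step, all the $a_i$ are equal.
\end{proof}

\subsection{Construction of Reed--Solomon codes}
Let $\cP^{[w]}$ be the span of all products of at most $w$ elements of $\cP$, including the empty product $1$. We call a finite set $\cS\subset\K\setminus\{0\}$ \emph{$w$-rich} if no nonzero polynomial in $\cP^{[w]}$ vanishes on all of $\cS$. If the polynomials in $\cP$ have degree at most $\Delta$, then any $w\Delta+1$ nonzero elements form a $w$-rich set. Since $\alpha_j$ appears in at most $m$ rows of $\mathbf M(\alpha)$, all sections of this matrix lie in $\cP^{[m]}$.

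By Gaussian elimination, $\cP$ has a basis $p_0,\dots,p_{k-1}$ with
\begin{equation}
\label{eq:echelon}
p_t=x^{e_t}+(\text{terms of higher degree}),\qquad e_0<e_1<\dots<e_{k-1}.
\end{equation}
For Reed--Solomon and Gabidulin codes, this is the monomial basis.

\begin{claim}
\label{claim}
Suppose that (\ref{eq:hall}) holds. Given a $2m$-rich set $\cS$ and the values of $p_0,\dots,p_{k-1}$ on it, one can find $\alpha\in\cS^{n'}$ such that $\mathbf M(\alpha)$ has full column rank, in time polynomial in $n$ and $|\cS|$.\hfill$\diamond$
\end{claim}

The proof is in Section \ref{sec:algebraic}. The points that it returns need not be distinct and may lie in an extension of the desired field. One more pass repairs both defects.

\begin{theorem}
\label{thm:rs}
Let $\mathcal A$ be any set of $n+k-1$ elements of a finite field $\F$. If (\ref{eq:hall}) holds, then one can construct, in time polynomial in $n$, an $[n,k]$ Reed--Solomon code with evaluation points in $\mathcal A$ and a generator matrix of it that satisfies (\ref{eq:zeros}).\hfill$\diamond$
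\end{theorem}
\begin{proof}
Let $\K$ be the smallest extension of $\F$ with more than $2m(k-1)+1$ elements. If $\K\neq\F$, then $\K$ has polynomial size and can be built by exhaustive search. Apply Claim \ref{claim} with $2m(k-1)+1$ nonzero elements of $\K$.

Let $\mathbf R(\alpha)$ be the matrix whose rows are the coefficient vectors of
\[
x^l\prod_{j\in\cZ_i'}(x-\alpha_j),\qquad i\in[m],\quad 0\leq l<d_i.
\]
The rows with a given $i$ are independent and lie in $\cB_i(\alpha)$. So $\mathbf R(\alpha)$ has full row rank at the point given by the claim.

Fix $j$ and let $\Omega=\{i:j\in\cZ_i'\}$. If $\Omega$ is nonempty, the sets indexed by it have a common element, so (\ref{eq:hall}) gives $\sum_{i\in\Omega}d_i\leq k-1$. Thus $\alpha_j$ appears in at most $k-1$ rows, linearly in each. With the other coordinates fixed, at most $k-1$ values of $\alpha_j$ lower the rank.

For $j=1,\dots,n'$ in turn, replace $\alpha_j$ by an element of $\mathcal A$ that keeps the rank full and, if $j\leq n$, differs from $\alpha_1,\dots,\alpha_{j-1}$. At most $(k-1)+(n-1)$ elements are excluded, so this is possible. Finally, complete $\mathbf R(\alpha)$ to an invertible matrix over $\F$ and evaluate the corresponding polynomials at $\alpha_1,\dots,\alpha_n$.
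\end{proof}

\subsection{Construction of Gabidulin codes}
For Gabidulin codes, the degree in $\alpha_j$ can be exponential in $k$, so trying more values than the degree is too slow. However, the columns of the generator matrix depend $\F_q$-linearly on the points, and the degree in each $\F_q$-coordinate is small.

When $q>m$, this gives an algorithm that does not need Claim \ref{claim}. It applies to any starting code, and to the subspace constraints of \cite{gxyz}. The constraints (\ref{eq:zeros}) are the case where $V_i$ is spanned by the unit vectors indexed by $\cZ_i$.

\begin{theorem}
\label{thm:gab}
Let $q>m$, let $\mathbf G_0\in\F_{q^s}^{k\times n}$ have rank $k$, and let $V_1,\dots,V_m\subset\F_q^n$ be subspaces with
\begin{equation}
\label{eq:subspaces}
\dim\bigcap_{i\in\Omega}V_i+\sum_{i\in\Omega}d_i\leq k\qquad\text{for all nonempty }\Omega\subset[m].
\end{equation}
In time polynomial in $n$, one can find invertible matrices $\mathbf T\in\F_{q^s}^{k\times k}$ and $\mathbf A\in\F_q^{n\times n}$ such that, for each $i$, the rows of $\mathbf T\mathbf G_0\mathbf A$ in group $i$ are orthogonal to $V_i$.

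In particular, if (\ref{eq:hall}) holds, $q>m$ and $s\geq n$, one can construct in polynomial time an $[n,k]$ Gabidulin code over $\F_{q^s}$ with a generator matrix that satisfies (\ref{eq:zeros}).\hfill$\diamond$
\end{theorem}
\begin{proof}
Enlarge each $V_i$ to a space $V_i'\subset\F_q^{n'}$ of dimension $k-d_i$ by adding unit vectors in new coordinates used by no other space. This preserves (\ref{eq:subspaces}). For $\mathbf X\in\F_{q^s}^{k\times n'}$, let
\[
\cB_i(\mathbf X)=\{f\in\F_{q^s}^k: f\mathbf Xv=0\text{ for all }v\in V_i'\},
\]
which has dimension at least $d_i$. Call $\mathbf X$ \emph{good} if the sum of these spaces is direct. It suffices to find a good matrix of the form $(\mathbf G_0\mathbf A\mid\mathbf Y)$ with $\mathbf A$ invertible over $\F_q$. The rows of $\mathbf T$ are then obtained by taking $d_i$ independent vectors from each $\cB_i$ and completing to a basis.

\medskip\noindent\textbf{Step 1: some good matrix.}
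Put $U_r=(V_i')^\perp$ if row $r$ is in group $i$, and $U_r=\F_q^{n'}$ if it is free. Let row $r$ of $\mathbf X$ be a combination of a basis of $U_r$ with unknown coefficients. Let $\mathbf X_i$ be the square matrix of products of the $k-d_i$ rows outside group $i$ with a basis of $V_i'$. If $\mathbf X_i$ is invertible, then $\cB_i(\mathbf X)$ consists exactly of the vectors supported on group $i$. Hence $\mathbf X$ is good if all the $\mathbf X_i$ are invertible.

Rado's theorem \cite{rado} states that finite sets of vectors have linearly independent representatives if and only if any $u$ of the sets together span a space of dimension at least $u$. The representatives can be found in polynomial time by matroid intersection \cite{edmonds}. Fix $i$, and apply this to the bases of the $U_r$, viewed as linear forms on $V_i'$, for the rows $r$ outside group $i$.

To check the hypothesis, let $R$ be a nonempty set of such rows. If $R$ contains a free row, the span has dimension $k-d_i\geq|R|$. Otherwise, let $\Omega$ be the set of groups that meet $R$. By (\ref{eq:subspaces}), the span has dimension
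\[
k-d_i-\dim\Big(V_i'\cap\bigcap_{l\in\Omega}V_l'\Big)\geq\sum_{l\in\Omega}d_l\geq|R|.
\]
So for each $i$ we can find coefficients that make $\mathbf X_i$ invertible. Each $\det\mathbf X_i$ has degree at most one in each coefficient. Lemma \ref{lem:merge}, with $m+1$ elements of $\F_q$ as $\cS$, therefore gives a good $\mathbf X$.

\medskip\noindent\textbf{Step 2: moving to the given code.}
Since $\mathbf G_0$ has rank $k$, we can write this matrix as $(\mathbf G_0\mathbf A_0\mid\mathbf Y)$ with $\mathbf A_0\in\F_{q^s}^{n\times n}$. Keep $\mathbf Y$ and regard the entries of $\mathbf A$ as variables. The matrix $\mathbf X=(\mathbf G_0\mathbf A\mid\mathbf Y)$ is good exactly when the system
\[
f_i\mathbf Xv=0\quad(i\in[m],\ v\text{ in a basis of }V_i'),\qquad\text{where }f_m=-(f_1+\dots+f_{m-1}),
\]
in the unknowns $f_1,\dots,f_{m-1}$ has only the zero solution. Let $\mathbf N(\mathbf A)$ be its coefficient matrix.

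Adding $y$ to the entry $\mathbf A_{lj}$ adds $yv_j(f_ig_l)$ to the equation for $(i,v)$, where $g_l$ is column $l$ of $\mathbf G_0$. The linear forms $f_1g_l,\dots,f_mg_l$ sum to zero, so this perturbation has rank at most $m-1$. Hence every section of $\mathbf N$ has degree at most $m-1$. The sections of $\mathbf A$ itself have degree at most one.

Now $\mathbf N$ has full column rank at $\mathbf A_0$, and $\mathbf A$ has full rank at the identity. Lemma \ref{lem:merge}, with the same $\cS$, gives an invertible $\mathbf A$ over $\F_q$ for which $\mathbf X$ is good.

\medskip
For the last statement, take $\mathbf G_0=(\beta_j^{q^t})_{t,j}$ with $\beta_1,\dots,\beta_n$ independent over $\F_q$. Then $\mathbf G_0\mathbf A$ generates the Gabidulin code with the points $(\beta_1,\dots,\beta_n)\mathbf A$.
\end{proof}

\begin{remark}
The only property of $\F_q$ used above is that it has $m+1$ elements, so the proof also covers Gabidulin codes in characteristic zero \cite{yrh}. It also works for $(\mathbf G_1\mathbf A_1\mid\dots\mid\mathbf G_L\mathbf A_L)$ in place of $\mathbf G_0\mathbf A$, where each $\mathbf G_l$ has rank $k$ and each $\mathbf A_l$ is required to have full column rank. This covers linearized Reed--Solomon codes \cite{liu} when $q>m$ and $s$ is at least $k$ and at least the length of each block.
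\end{remark}

When $q\leq m$, we can pass to a larger base field.

\begin{corollary}
\label{cor:mrd}
Let $q$ be any prime power and $r=\lceil\log_q(m+1)\rceil$. If (\ref{eq:hall}) holds, one can construct in polynomial time an $[n,k]$ code over $\F_{q^{rn}}$ that is MRD with respect to $\F_q$, with a generator matrix that satisfies (\ref{eq:zeros}).\hfill$\diamond$
\end{corollary}
\begin{proof}
Apply Theorem \ref{thm:gab} with the base field $\F_{q^r}$. The rank of a vector over $\F_q$ is at least its rank over $\F_{q^r}$.
\end{proof}

Alternatively, Claim \ref{claim} gives a Gabidulin code for $\F_q$ itself, in time that is polynomial for any fixed number of sources.

\begin{theorem}
\label{thm:smallq}
Let $q$ be any prime power and $s\geq\max\{n,k+\log_q(2m)\}$. If (\ref{eq:hall}) holds, one can construct in time $(qs)^{O(m)}$ an $[n,k]$ Gabidulin code over $\F_{q^s}$ with a generator matrix that satisfies (\ref{eq:zeros}).\hfill$\diamond$
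\end{theorem}
\begin{proof}
Let $\cS$ consist of the nonzero elements of $\F_{q^s}$ that have at most $2m+1$ nonzero coordinates in a fixed basis over $\F_q$. Then $|\cS|\leq(qs)^{2m+1}$. We first show the following:
\begin{quote}
If $h\in\cP^{[2m]}$ is nonzero, $g$ is a nonzero linearized polynomial, and $\deg(gh)<q^s$, then $gh$ is nonzero at some point of $\cS$.
\end{quote}
By the degree bound, $gh$ is a nonzero function on $\F_{q^s}$. Linearized polynomials are linear forms in the coordinates $a_1,\dots,a_s\in\F_q$, so this function is a polynomial in them of total degree at most $2m+1$. Reduce it using $a_l^q=a_l$, choose a monomial that remains, and set all variables outside this monomial to zero. What is left is a nonzero reduced polynomial in at most $2m+1$ variables, and it has a non-root over $\F_q$. This non-root is not the zero vector because $g(0)=0$, so it lies in $\cS$.

The polynomials in $\cP^{[2m]}$ have degree at most $2mq^{k-1}\leq q^{s-1}$. Taking $g=x$ shows that $\cS$ is $2m$-rich, and Claim \ref{claim} gives a point $\alpha$.

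It remains to make $\alpha_1,\dots,\alpha_n$ independent. For $j=1,\dots,n$ in turn, let $h\in\cP^{[m]}$ be a nonzero section of $\mathbf M$ in $\alpha_j$ through the current point. Let $g$ be the linearized polynomial whose roots are the $\F_q$-span of $\alpha_1,\dots,\alpha_{j-1}$. Then $\deg(gh)\leq q^{n-1}+q^{s-1}/2<q^s$. So some element of $\cS$ lies outside this span and keeps the rank of $\mathbf M$ full. We find one by trial and make it the new $\alpha_j$.
\end{proof}

\subsection{Subcodes with the largest distance}
Suppose now that $\sum_id_i=k$ and that (\ref{eq:hall}) may fail. Let
\begin{equation}
\label{eq:ell}
\ell=\max_{\emptyset\neq\Omega\subset[m]}\Big(\Big|\bigcap_{i\in\Omega}\cZ_i\Big|+\sum_{i\in\Omega}d_i\Big).
\end{equation}
A matrix of rank $k$ can satisfy (\ref{eq:zeros}) only if $\ell\leq n$. The Singleton bound, applied to the rows in a maximizing $\Omega$, shows that the Hamming and rank distances are then at most $n-\ell+1$ \cite{yh1,yh2}.

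\begin{theorem}
\label{thm:subcode}
Suppose that $\ell\leq n$. In polynomial time, one can construct a matrix of rank $k$ that satisfies (\ref{eq:zeros}) and generates
\begin{enumerate}[label=(\roman*)]
\item a subcode of a Reed--Solomon code with Hamming distance $n-\ell+1$, over any finite field with at least $n+\ell-1$ elements, or
\item a subcode of a Gabidulin code with rank distance $n-\ell+1$, over $\F_{q^s}$ for any $q>m$ and $s\geq n$.\hfill$\diamond$
\end{enumerate}
\end{theorem}
\begin{proof}
Compute $\ell$ as in Appendix \ref{appx:cuts}. Condition (\ref{eq:hall}) holds with $\ell$ in place of $k$. Use Theorem \ref{thm:rs} or \ref{thm:gab} to build a code of dimension $\ell$, and delete the $\ell-k$ free rows. The distance is at least $n-\ell+1$, which meets the upper bound.
\end{proof}

\section{Proof of Claim \ref{claim} (and More)}
\label{sec:algebraic}
Sending an evaluation point to zero turns a root constraint into a constraint on the lowest order terms. The recursion therefore has to handle both kinds of constraint. We set up this larger problem, state the result for it, and give first an outline and then the full proof. We will not assume any existence theorem.

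\subsection{Problem Setup}
Let $p_0,\dots,p_{k-1}$ be as in (\ref{eq:echelon}), and put $\cP_t=\operatorname{span}\{p_t,\dots,p_{k-1}\}$. A \emph{block} is a pair $(\cZ,t)$ with $\cZ\subset[n]$ and $t\geq0$ whose \emph{weight} $d=k-t-|\cZ|$ is at least $1$. For $\alpha\in\K^n$, let
\[
\cB(\cZ,t;\alpha)=\{f\in\cP_t:f(\alpha_j)=0\text{ for all }j\in\cZ\}.
\]
An \emph{instance} $I$ is a list of blocks $(\cZ_i,t_i)$, $i\in[m]$, with weights $d_i$. The \emph{slack} of a nonempty set $\Omega\subset[m]$ is
\begin{equation}
\label{eq:slack}
\delta(\Omega)=k-\min_{i\in\Omega}t_i-\Big|\bigcap_{i\in\Omega}\cZ_i\Big|-\sum_{i\in\Omega}d_i.
\end{equation}
Singletons have slack zero. We call $I$ \emph{admissible} if no set has negative slack. In that case $m\leq\sum_id_i\leq k$.

A point $\alpha$ \emph{solves} $I$ if the sum of the spaces $\cB(\cZ_i,t_i;\alpha)$ is direct. Equivalently, the matrix $\mathbf M_I(\alpha)$ of the system
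\[
f_i(\alpha_j)=0\quad(i\in[m],\ j\in\cZ_i),\qquad f_1+\dots+f_m=0,\qquad f_i\in\cP_{t_i},
\]
has full column rank. As before, its sections lie in $\cP^{[m]}$. So if $\cS$ is $2m$-rich, Lemma \ref{lem:merge} applies to any two instances with at most $m$ blocks.

\subsection{Main Result}
\begin{theorem}
\label{thm:main}
Given an admissible instance $I$ with $m$ blocks, a $2m$-rich set $\cS$, and the values of $p_0,\dots,p_{k-1}$ on $\cS$, one can find a point of $\cS^n$ that solves $I$, in time polynomial in $n$, $k$ and $|\cS|$.\hfill$\diamond$
\end{theorem}

Claim \ref{claim} is the case of the blocks $(\cZ_i',0)$, whose admissibility is (\ref{eq:hall}). The running time does not depend on the exponents $e_t$, which is what made Theorem \ref{thm:smallq} possible.

Theorem \ref{thm:main} also gives an algorithm for arbitrary polynomial codes, in every characteristic. The existence of suitable points for these codes is due to Brakensiek \textit{et al.} \cite{bdg2}.

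\begin{corollary}
Let $\cP$ be any $k$-dimensional space of polynomials of degree at most $\Delta$ over a finite field with more than $2m\Delta+n$ elements. If (\ref{eq:hall}) holds, one can find, in time polynomial in $n$ and $\Delta$, distinct points $\alpha_1,\dots,\alpha_n$ and a basis of $\cP$ whose evaluations form a matrix of rank $k$ that satisfies (\ref{eq:zeros}).\hfill$\diamond$
\end{corollary}
\begin{proof}
Apply Claim \ref{claim}, and then reselect $\alpha_1,\dots,\alpha_n$ in turn. At most $m\Delta$ values of $\alpha_j$ lower the rank of $\mathbf M$, and at most $n-1$ values were used before. For $j\leq k$, we also avoid the at most $\Delta$ roots of some nonzero polynomial in $\cP$ that vanishes at $\alpha_1,\dots,\alpha_{j-1}$. This makes the first $k$ columns independent.
\end{proof}

\subsection{Sketch of the proof of Theorem \ref{thm:main}}
If a proper set of two or more blocks has slack zero, we replace it by one larger block and solve the inside and the outside separately. The two answers may disagree in every coordinate, and we merge them by Lemma \ref{lem:merge}.

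Otherwise, we look at the blocks with the smallest $t_i$. If there is only one, its lowest order term cannot be cancelled by the others, so we raise its $t_i$. If there are several, we send a suitable point to zero, which costs at most one unit of slack. Once the smaller instance is solved, we move that point back into $\cS$.

Only the first step branches, and it divides the quantity $m-1$ between the two branches. This keeps the recursion tree small.

\subsection{Proof of Theorem \ref{thm:main}}
We describe a recursive procedure. No call has more blocks than the original instance, so the same $\cS$ serves throughout. If $m=1$, every point solves $I$ and we return any point of $\cS^n$.

Let $m\geq2$ and $\tau=\min_it_i$. We distinguish the following cases, which can be told apart in polynomial time by Appendix \ref{appx:cuts}.
\begin{enumerate}[label=Case \arabic*.,leftmargin=3.5\parindent]
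\item Some $\Omega$ with $2\leq|\Omega|\leq m-1$ has $\delta(\Omega)=0$.
\item All such sets have $\delta(\Omega)\geq1$, and
\begin{enumerate}[label=Case 2\alph*.,leftmargin=3\parindent]
\item exactly one block has $t_i=\tau$, or
\item at least two blocks have $t_i=\tau$.
\end{enumerate}
\end{enumerate}

\noindent\textbf{Case 1:}
Put $\cZ_0=\bigcap_{i\in\Omega}\cZ_i$ and $t_0=\min_{i\in\Omega}t_i$. Since $\delta(\Omega)=0$, the pair $(\cZ_0,t_0)$ is a block of weight $\sum_{i\in\Omega}d_i$. Let $I'$ consist of the blocks in $\Omega$. Let $I''$ consist of $(\cZ_0,t_0)$ and the blocks outside $\Omega$.

Both instances are admissible. Indeed, for $\Omega_1\subset[m]\setminus\Omega$, the slack of $\{0\}\cup\Omega_1$ in $I''$ equals the slack of $\Omega\cup\Omega_1$ in $I$, and all other slacks are inherited. We solve $I'$ and $I''$ recursively and use Lemma \ref{lem:merge} to get a point $\alpha$ that solves both.

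Suppose that $\sum_if_i=0$ with $f_i\in\cB(\cZ_i,t_i;\alpha)$. Then $f_0=\sum_{i\in\Omega}f_i$ lies in $\cB(\cZ_0,t_0;\alpha)$. As $\alpha$ solves $I''$, we get $f_0=0$ and $f_i=0$ for $i\notin\Omega$. As $\alpha$ solves $I'$, the remaining $f_i$ vanish too. Hence $\alpha$ solves $I$.

\medskip\noindent\textbf{Case 2a:}
Say $t_1=\tau$. In any relation $\sum_if_i=0$, the polynomials $f_2,\dots,f_m$ lie in $\cP_{\tau+1}$, and hence so does $f_1$.

If $d_1\geq2$, replace the first block by $(\cZ_1,\tau+1)$. For a set containing this block, $\min t_i$ rises by one and $\sum d_i$ falls by one, so no slack changes. We solve the new instance, and its solution solves $I$.

If $d_1=1$, let $I'$ be $I$ without the first block, and solve it. Since $|\cZ_1|=k-\tau-1$, the matrix
\[
\mathbf Q(\alpha)=\big(p_t(\alpha_j)\big)_{j\in\cZ_1,\ \tau<t<k}
\]
is square. We make it invertible by choosing its rows one at a time. Before each choice, some nonzero polynomial in $\cP_{\tau+1}$ vanishes at the points chosen so far. It does not vanish on all of $\cS$, so some element of $\cS$ increases the rank.

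The sections of $\mathbf Q$ lie in $\cP^{[1]}$. Lemma \ref{lem:merge} therefore gives a point $\alpha$ that solves $I'$ and makes $\mathbf Q(\alpha)$ invertible. In any relation, $f_1$ then vanishes because of $\mathbf Q$, and the other terms vanish because $\alpha$ solves $I'$.

\medskip\noindent\textbf{Case 2b:}
Say $t_1=t_2=\tau$. If $\cZ_1=\cZ_2$, then $\delta(\{1,2\})=-d_1<0$, which is impossible. So, after swapping the two blocks if necessary, there is some $j\in\cZ_1\setminus\cZ_2$. Form $I'$ by replacing
\[
(\cZ_i,t_i)\quad\text{with}\quad(\cZ_i\setminus\{j\},\,t_i+1)\qquad\text{for every $i$ with }j\in\cZ_i.
\]
The weights do not change, the intersections do not grow, and $\min t_i$ rises by at most one on any set. So each slack falls by at most one, which is harmless when $2\leq|\Omega|\leq m-1$. Singletons keep slack zero. For $\Omega=[m]$, the minimum is still $\tau$ because the second block is untouched, so the slack does not fall. Hence $I'$ is admissible, and we solve it.

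Keep all coordinates of this solution except the $j$th, which we replace by a variable $y$. In $\mathbf M_I$, divide the row of each equation $f_i(y)=0$ by $y^{e_{t_i}}$. By (\ref{eq:echelon}), the entries are still polynomials. At $y=0$, this row says that the coefficient of $p_{t_i}$ in $f_i$ is zero, that is, $f_i\in\cP_{t_i+1}$. Thus the divided system at $y=0$ is equivalent to the system of $I'$, and it has only the zero solution.

It follows that some maximal minor of the divided matrix is a nonzero polynomial in $y$. The corresponding minor of $\mathbf M_I$ is that polynomial times a power of $y$, so it is a nonzero element of $\cP^{[m]}$. Hence some $y\in\cS$ gives a solution of $I$, and we find it by trial.

\medskip\noindent\textbf{Running time:}
None of the quantities $m$, $\sum_id_i$ and $|\bigcup_i\cZ_i|$ increases in a recursive call. Case 1 lowers the first, Case 2a the second, and Case 2b the third. So the depth is at most $m+k+n$.

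Only Case 1 makes two calls. They have $m'=|\Omega|$ and $m''=m-|\Omega|+1$ blocks, where
\[
m',m''\geq2\qquad\text{and}\qquad(m'-1)+(m''-1)=m-1.
\]
By induction, the recursion tree of an instance with $m\geq2$ blocks has at most $m-1$ leaves. It therefore has $O(m(n+k))$ nodes. Each node needs $O(m^3)$ minimum cuts and $O(n|\cS|)$ rank computations, on matrices with $O(mk)$ rows and columns.\qed

\section{Conclusion}
\label{sec:conclusion}
Every zero pattern allowed by the GM-MDS theorem can be realized by a Reed--Solomon code in deterministic polynomial time, over the same fields as in the existence theorem. The same is true for Gabidulin codes once the base field has more elements than there are sources. In particular, the codes of \cite{yh2} for networks with any number of sources can be built without randomness over such fields, and they are decoded by the usual algorithms.

Two questions remain. The first is whether Gabidulin codes can be constructed in deterministic polynomial time when $q$ is fixed and $m$ grows. The set $\cS$ is the only obstacle in our proof, but a $2m$-rich set for linearized polynomials has at least $\dim\cP^{[2m]}$ elements, so one would have to use the particular minors that arise. The second is whether a single code that serves all admissible patterns at once can be found in polynomial time. Our algorithms read the pattern, and they do not address this question.

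\appendix
\section{Finding sets of minimum slack}
\label{appx:cuts}
Hall-type conditions are routinely checked by network flows; see \cite{bgm1} for a closely related use. We give the reduction that we need.

For finite sets $\mathcal N_1,\dots,\mathcal N_m$, let
\[
\phi(\Omega)=\Big|\bigcup_{i\in\Omega}\mathcal N_i\Big|-\sum_{i\in\Omega}d_i.
\]
Join a source to each $i\in[m]$ with capacity $d_i$. Join $i$ to each element of $\mathcal N_i$ with infinite capacity, and join each element to a sink with capacity $1$. Among the cuts whose source side meets $[m]$ in $\Omega$, the smallest has capacity $\phi(\Omega)+\sum_{i\in[m]}d_i$. An index can be forced into $\Omega$ by identifying it with the source, and forced out by deleting it. Hence a single minimum cut minimizes $\phi$ subject to any such requirements.

To compute (\ref{eq:ell}), take $\mathcal N_i=[n]\setminus\cZ_i$. Then $\ell=n-\min_{\Omega\neq\emptyset}\phi(\Omega)$, and $m$ cuts suffice. This also tests (\ref{eq:hall}).

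For (\ref{eq:slack}), take $\mathcal N_i$ to be the disjoint union of $[n]\setminus\cZ_i$ and $\{t_i,\dots,k-1\}$. Then $\delta(\Omega)=\phi(\Omega)-n$. Forcing two indices in and a third out, in all $O(m^3)$ ways, finds the least slack among the sets with $2\leq|\Omega|\leq m-1$.

\end{document}
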